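# Fully localized three-dimensional solitary water waves of arbitrarily large momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known fully localized solitary waves of the three-dimensional gravity–capillary water-wave problem are small perturbations of still water. We construct solitary waves with no smallness assumption, for every positive surface tension and in finite or infinite depth. They minimize the energy at prescribed momentum. The momentum can be any number above a threshold, which is zero for Bond numbers at least 1/3. The free surface may overhang and touch itself. We prove that it is a smooth graph outside a bounded set. Above the bed and off a closed set of zero area, it consists locally of one smooth sheet or of two $C^{1,1/4}$ sheets in contact. As the momentum tends to infinity, the speed tends to zero and the lowest point of the surface approaches the bed, or descends without bound in deep water.

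## 1. Introduction

### 1.1 The problem and previous results

Let $g,\sigma>0$ be the gravity and the surface tension, and let $d\in(0,\infty]$ be the depth. A classical fully localized solitary wave of speed $c$ is a nontrivial solution, decaying in all horizontal directions, of

$$
\begin{aligned}
&\Delta\phi=0\quad(-d<z<\eta(x,y)),\qquad \phi_z=0\quad(z=-d),\\
&(\nabla\phi-ce_1)\cdot\nu=0,\qquad -c\phi_x+\tfrac12|\nabla\phi|^2+g\eta=\sigma\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\quad(z=\eta).
\end{aligned}\tag{1.1}
$$

The Bond number and the least speed of linear waves are given by

$$
\beta=\frac{\sigma}{gd^2},\qquad c_*^2=\inf_{k>0}\frac{(g+\sigma k^2)\tanh(kd)}{k}.
$$

For $\beta\ge1/3$ one has $c_*^2=gd$. The best previous results are the following.

* For $\beta>1/3$, small waves were constructed by Groves and Sun [12]. Buffoni, Groves, Sun and Wahlén [4] obtained a conditionally stable set of waves by minimizing the energy at small momentum in a small Sobolev ball.
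* For $\beta>1/3$, Gui, Lai, Liu, Wei and Yang [14] constructed waves near the KP-I lump and studied their stability [15]. Groves and Wahlén [13] treat Beltrami flows.
* Buffoni, Groves and Wahlén constructed small waves for $0<\beta<1/3$ [5] and for $d=\infty$ [6].
* Lokharu and Nilsson [18] proved nonexistence for $\sigma=0$.

All these constructions perturb a weakly nonlinear model equation. The first nonperturbative result for genuinely three-dimensional inviscid water waves is the recent global bifurcation theorem of Hilder, To and Wahlén [16], which concerns doubly periodic waves. Localized waves of finite amplitude have been computed numerically (see [21]), but to my knowledge there has been no existence theorem for them.

### 1.2 The variational problem

Already in two dimensions, computed solitary waves overhang and then touch themselves as they grow [19]. We therefore work in a class that permits both effects.

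Write $X=(x,y,z)=(x',z)$, $D=\{z>-d\}$ and $F_f=\{z<f(x')\}$, so that $F_0=\{z<0\}$. For an open set $O$, let $\mathcal G(O)$ consist of the real functions that lie in $GSBV^2(O\cap B)$ for every ball $B$. This means that on $O\cap B$ the truncations of $\phi$ are in $SBV$, the approximate gradient $\nabla\phi$ is in $L^2$, and the jump set $J_\phi$ has finite area.

A *configuration* $S=(F,\phi)$ consists of a set $F\supset\mathbb R^3\setminus D$ of locally finite perimeter and a function $\phi\in\mathcal G(D)$ vanishing outside $F$. The water is $F\cap D$ and the air is $\mathbb R^3\setminus F$. The velocity is $u=\nabla\phi$, extended by zero. Let $\nu$ be the outer normal on the reduced boundary $\partial^*F$, and let $F^{(1)}$ be the set of density points of $F$. Put

$$
\Gamma=J_\phi\cap F^{(1)},\qquad \mu=\mathcal H^2\llcorner\partial^*F+2\,\mathcal H^2\llcorner\Gamma,\qquad \Sigma=\operatorname{supp}\mu .
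$$

We call $\Sigma$ the free surface. On $\Gamma$ two of its sheets are in contact, so the area there counts twice. The energy is $E=K+U$, where

$$
K=\frac12\int|u|^2,\qquad U=g\int_{F\triangle F_0}|z|+\sigma A,\qquad A=\int_{\partial^*F}(1-\nu_3)\,d\mathcal H^2+2\mathcal H^2(\Gamma).
$$

A *state* is a configuration of finite energy.

Fix an even cutoff $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal to 1 on $[-1,1]$, and let $\chi_R(X)=\chi_0(x/R)\chi_0(y/R)\chi_0(z/R)$. The horizontal field $w_R=(\partial_y,-\partial_x,0)(y\chi_R)$ is divergence free and equals $e_1$ on $Q_R=(-R,R)^3$. The *momentum* of a state is

$$
P=\lim_{R\to\infty}\int u\cdot w_R .
$$

Section 3 shows that the limit exists. For a smooth decaying graph with surface potential $\xi$, these are the usual quantities

$$
U=\int\tfrac g2\eta^2+\sigma\big(\sqrt{1+|\nabla\eta|^2}-1\big),\qquad P=\int\eta\,\xi_x .
$$

A *ground state* of momentum $p$ is a minimizer for $I(p)=\inf\{E(S):P(S)=p\}$.

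### 1.3 The result

**Theorem.** *Let $g,\sigma>0$ and $0<d\le\infty$. There is $p_*\in[0,\infty)$, with $p_*=0$ if $\beta\ge1/3$, such that ground states exist for every momentum $p>p_*$ and for no $p\in(0,p_*)$. Let $S$ be any ground state of momentum $p>p_*$, and put*

$$
c=2K/p,\qquad V=u-ce_1,\qquad \Pi=cu_1-\tfrac12|u|^2-gz .
$$

**(a) Equations.** *We have $0<c<c_*$, and $S$ solves the steady Euler equations with surface tension:*

$$
\int_{F\cap D}V\cdot\nabla\zeta=0,\tag{1.2}
$$

$$
\int_{F\cap D}\big[(V\otimes V+\Pi\,\mathrm{Id}):\nabla\Psi-g\Psi_3\big]=\sigma\int\operatorname{div}_\Sigma\Psi\,d\mu .\tag{1.3}
$$

*Here $\zeta\in\mathcal G(D)$ is any function with bounded support and $J_\zeta\subset\partial^*F\cup\Gamma$, and $\Psi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ is any field tangent to the bed.*

**(b) Regularity.** *$\Sigma=\partial^*F\cup\Gamma$ up to an $\mathcal H^2$-null set. Outside a bounded, relatively closed, $\mathcal H^2$-null subset, each point of $\Sigma\cap D$ has a neighbourhood in which, after a rotation, one of the following holds.*

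* *The water lies on one side of a $C^\infty$ graph, $\phi$ is smooth up to it, and on it $V\cdot\nu=0$ and $\Pi=\sigma\operatorname{div}_\Sigma\nu$.*
* *$\Sigma$ consists of two $C^{1,1/4}$ graphs $f^-\le f^+$ with air between them. From each water side, $\phi$ is $C^{1,1/4}$ up to the graph and $V\cdot\nu=0$.*

**(c) Localization.** *Outside a bounded set, $\Sigma$ is the graph of a smooth function $\eta$ and (1.1) holds. At infinity $\eta,\nabla\eta,u\to0$, and $\eta$ does not vanish identically near infinity.*

**(d) Large amplitude.** *As $p\to\infty$,*

$$
c\le Cp^{-1/3},\quad \inf_\Sigma z\to-d\quad(d<\infty);\qquad c\le Cp^{-1/5},\quad \inf_\Sigma z\le-p^{2/5}/C\quad(d=\infty).
$$

**(e) Classical range.** *There is $p_1>0$ such that, if $p<p_1$, then $\Sigma$ is an entire smooth graph and (1.1) holds everywhere. There is $\beta_0<1/3$ such that $p_*<p_1$ for all $\beta>\beta_0$.*

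**(f) Stability.** *If $P(S_n)\to p$ and $E(S_n)\to I(p)$, then after horizontal translations a subsequence converges to a ground state $S'$ of momentum $p$, in the sense that*

$$
\|u_n-u'\|_2+\int_{F_n\triangle F'}|z|+|A(S_n)-A(S')|\to0 .
$$

By (f), a motion that conserves momentum, does not gain energy, and starts with momentum near $p$ and energy near $I(p)$ stays near the set of ground states for as long as it exists. No bound on higher norms is required. Part (e) is new even among small waves: it covers $\beta=1/3$ and gives stable classical waves for some $\beta<1/3$.

For $p\ge p_1$ the waves are solutions in the sense of (a)–(c). I do not exclude self-contact, singular points or contact with the bed, and I expect contact to occur for large $p$. The infimum in (d) is over all of $\Sigma$, including its contact part. Any trapped air is at atmospheric pressure. Uniqueness and continuity in $p$ are not claimed.

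**Method and credits.** We treat the water-wave problem as a free-discontinuity problem. The double counting of $\Gamma$ comes from the relaxation theorem of Braides, Chambolle and Solci [2]. Existence follows Lions's concentration-compactness scheme [17]. Strict subadditivity comes from stretching the transverse variable; such rescalings are familiar from [20] and occur in [18]. The decay argument follows De Giorgi's blow-up method [10, 11], and the iteration in Lemma 8 is in the spirit of [3, 7]. The two main new steps are an approximation of arbitrary states by graphs (Section 3) and the decoupling of sheets in contact (Lemma 8).

## 2. Conventions and cited results

Choose units so that $\sigma=1$ and $d\in\{2,\infty\}$. Constants $C$ may depend on $g$. Put $\Omega_0=F_0\cap D$, $D_1=D\cap\{z<1\}$ and $Q_R'=(-R,R)^2$. We write $[f,v]$ for the configuration $(F_f,v1_{F_f})$, and $E(S;B)$, $U(S;B)$ for the energies in a Borel set $B$. Inclusions between surfaces hold up to $\mathcal H^2$-null sets.

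For $|e|\le1$ define the nonnegative measure

$$
\mathcal X_e(S;B)=\frac12\int_B|u|^2+\mu(B)-\int_{\partial^*F\cap B}\nu\cdot e\,d\mathcal H^2 .
$$

Thus $E$ is $\mathcal X_{e_3}$ plus the gravitational term. We use three consequences of the identity $\int_{\partial^*F}\zeta\,\nu\cdot e=\int_F\partial_e\zeta$. First, a bound on $\mathcal X_e$ gives a local bound on $\mathcal X_0$. Second, if $S=S'$ outside a compact subset of an open ball $B$, then $\mathcal X_e(S;B)-\mathcal X_e(S';B)$ is independent of $e$. Third,

$$
\int\zeta\,d\mu\le C\|\zeta\|_{C^1}\,U(S;\operatorname{supp}\zeta)\qquad\text{if }\zeta\in C_c^1,\ \operatorname{supp}\zeta\subset\{|z|\ge\tfrac14\}.\tag{2.1}
$$

We use the standard theory of $BV$ and $GSBV$ functions [1] and the following facts.

**(F1) Ambrosio's theorem** [1, Ch. 4]. Suppose $\|\nabla\psi_n\|_2+\mathcal H^2(J_{\psi_n})$ is bounded on a bounded open set. If the $\psi_n$ are uniformly bounded, a subsequence converges a.e. If $\psi_n\to\psi$ a.e. with $\psi$ finite, then $\psi\in GSBV^2$, $\nabla\psi_n\rightharpoonup\nabla\psi$, and $\mathcal H^2(J_\psi)\le\liminf\mathcal H^2(J_{\psi_n})$.

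**(F2) Lower semicontinuity** ([2]; also [9, Prop. 2.1]). In a ball $B\subset D$, suppose $1_{F_n}\to1_F$ and $\phi_n\to\phi$ in measure, with $\|u_n\|_2$ bounded. Then $\mu(B)\le\liminf\mu_n(B)$. The cited results give this for $\delta\int|u|^2+\mu(B)$, and one lets $\delta\to0$.

**(F3) Sobolev replacement.** If $Q$ is a cube and $\psi\in\mathcal G(Q)$, there is $v\in H^1(Q)$ with

$$
\|\nabla v\|_2\le C\|\nabla\psi\|_2,\qquad|\{v\ne\psi\}|\le C\,\mathcal H^2(J_\psi)^{3/2}.
$$

Indeed, Cagnetti, Chambolle and Scardia [8] prove this for vector fields, with symmetrized gradients in place of gradients. Apply their theorem to $\psi e_1$. If the exceptional set has measure at most $|Q|/2$, Korn's inequality bounds the full gradient; the skew matrix in that inequality is controlled because the gradients agree on half of $Q$. Otherwise take $v=0$.

**(F4) Gluing.** Suppose $S=S'$ outside a set $\omega$. For a.e. $\rho$, the configuration equal to $S'$ in $Q_\rho$ and to $S$ outside has $\mu(\partial Q_\rho)\le2\mathcal H^2(\omega\cap\partial Q_\rho)$. By Fubini's theorem, some $\rho\in(\rho_1,\rho_2)$ makes this at most $C|\omega\cap Q_{\rho_2}\setminus Q_{\rho_1}|/(\rho_2-\rho_1)$.

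**(F5) Poincaré's inequality.** For $R\ge2$, on $(Q_{2R}\setminus Q_R)\cap D_1$ we have $\|v-b\|_2\le CR\|\nabla v\|_2$, where $b$ is the mean of $v$. The same holds on the full shell.

## 3. Approximating states by graphs

**Lemma 1.** *Let $O=\mathbb R^2$ or $Q_1'$, and let $F$ have locally finite perimeter. For $x'\in O$ and $B\subset O$ put $\widehat B=B\times(-1,1)$ and*

$$
m(x')=\int_{-1}^1(1_F-1_{F_0})\,dz,\qquad\kappa(B)=\int_{\partial^*F\cap\widehat B}(1-\nu_3).
$$

*Then*

$$
|Dm|(B)^2\le2\kappa(B)\big(|B|+\kappa(B)\big).\tag{3.1}
$$

*There are a set $Z\subset O$ and a function $f:O\to[-\frac12,\frac12]$, with Lipschitz constant at most an absolute constant, such that $F=F_f$ and $\partial^*F=\partial F_f$ in $\widehat{O\setminus Z}$. For every unit disc $B$, with all sets intersected with $O$,*

$$
|Z\cap B|+\int_B|\nabla f|^2+\mathcal H^2\big((\partial^*F\triangle\partial F_f)\cap\widehat B\big)\le C\kappa(2B)+C\,\big|B\cap\{|m|>\tfrac12\}\big|.\tag{3.2}
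$$

*Proof.* For a.e. $x'$, the segment over $x'$ meets $\partial^*F$ in finitely many points, at which the signs of $\nu_3$ alternate. Let $N^\pm(x')$ count the points of each sign. The coarea formula gives $\int_BN^\pm=\int_{\partial^*F\cap\widehat B}\nu_3^\pm$. Since $N^+-N^-\le1$,

$$
\int_BN^-\le\kappa(B),\qquad\mathcal H^2(\partial^*F\cap\widehat B)\le|B|+\kappa(B).\tag{3.3}
$$

Now (3.1) follows from $|Dm|(B)\le\int_{\partial^*F\cap\widehat B}(2-2\nu_3)^{1/2}$.

Let $Z$ contain the exceptional null set for slicing and the non-Lebesgue points of $m$. Add the points where $N^-\ge1$, or $|m|>\frac12$, or $\kappa(B_r(x'))>r^2$ for some $r\le1$. Vitali's covering lemma and (3.3) bound $|Z\cap B|$.

Off $Z$, the slice of $F$ is $(-1,m)$, and (3.1) gives $|Dm|(B_r(x'))\le Cr^2$ for $r\le1$. By the maximal function estimate for $BV$ functions, $m$ is Lipschitz on $O\setminus Z$. Extend it and truncate to obtain $f$. The remaining bounds follow from (3.3) on $Z\cap B$ and from $\int_{B\setminus Z}(\sqrt{1+|\nabla f|^2}-1)\le\kappa(B)$. ∎

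A *representation* of a state $S$ is a triple $(f,v,\omega)$ such that $S=[f,v]$ outside $\omega$. Here $f\in H^1(\mathbb R^2)$ is Lipschitz with $|f|\le\frac12$, $v$ is a Sobolev function with $\nabla v\in L^2(D_1)$, and $|\omega|<\infty$.

**Proposition 2.** *Let $S$ be a state, let $\gamma=\sup_XU(S;B_1(X))$, and let $f,Z$ be given by Lemma 1 with $O=\mathbb R^2$. Then for unit discs $B$,*

$$
|Z\cap B|+\|f\|_{H^1(B)}^2\le C\,U(S;\widehat{2B}).\tag{3.4}
$$

(i) *If $E(S)\le E_0$, there is a representation $(f,v,\omega)$ with $\|\nabla v\|_2\le C(E_0)\|u\|_2$ and $|\omega|\le C(E_0)\gamma^{1/2}$.*

(ii) *If $\Sigma\subset\{z\ge-a\}$ with $1\le a<d$, there is one with $\|\nabla v\|_2\le C_a\|u\|_2$ and $|\omega|\le C_a\,a\,U$. The constant $C_a$ is independent of $S$, and also of $a$ when $d=\infty$.*

*Proof.* Since $m^2\le2\int_{-1}^1|z|1_{F\triangle F_0}\,dz$, (3.2) gives (3.4). Let $W=F\triangle F_f$, so that $\partial^*W=\partial^*F\triangle\partial F_f$. Using (3.2) for $|z|<1$ and (2.1) for $|z|\ge1$, we get

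$$
|W\cap B_1(X)|+\mathcal H^2(\partial^*W\cap B_1(X))\le C\,U(S;B_4(X)).
$$

By the relative isoperimetric inequality, also $|W\cap B_1(X)|\le C\,U(S;B_4(X))^{3/2}$. Summing gives $|W|\le CU\min(1,\gamma^{1/2})$.

The map $\Theta(x',z)=(x',z+f(x')(1-|z|)_+)$ is uniformly bi-Lipschitz on $D_1$ and sends $\Omega_0$ onto $F_f\cap D$. Put $\psi=\phi\circ\Theta$ on $\Omega_0$. Since $J_\phi\cap F_f\subset\Gamma\cup\partial^*W$, the set $J_\psi$ has area at most $CU$ in total and at most $C\gamma$ in each unit ball. It suffices to replace $\psi$ by a Sobolev function $\tilde v$ on $\Omega_0$, with the stated bounds for $\|\nabla\tilde v\|_2$ and $|\{\tilde v\ne\psi\}|$. We then reflect $\tilde v$ across $z=0$ and put $v=\tilde v\circ\Theta^{-1}$.

(i) Cover $\Omega_0$ by boxes $\mathsf Q_j$ of side $2\ell$ on a lattice of spacing $\ell\ge1$. If $d=2$, let the boxes have the full height 2 instead. Put $H_j=\mathcal H^2(J_\psi\cap\mathsf Q_j)$. After an affine change of variables, (F3) gives $v_j\in H^1(\mathsf Q_j)$ with

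$$
\|\nabla v_j\|_2\le C_\ell\|\nabla\psi\|_{L^2(\mathsf Q_j)},\qquad|\{v_j\ne\psi\}|\le C(H_j/\ell)^{3/2}|\mathsf Q_j| .
$$

Choose $\ell=\ell(E_0)$ so that the last quantity is at most $|\mathsf Q_j|/32$. Then $v_j=v_k$ on half of each overlap, so $\|v_j-v_k\|_2\le C_\ell\|\nabla v_j-\nabla v_k\|_2$ there. Take a subordinate partition of unity $\theta_j$ and put $\tilde v=\sum\theta_jv_j$. On $\mathsf Q_k$,

$$
\nabla\tilde v=\sum_j\theta_j\nabla v_j+\sum_j(v_j-v_k)\nabla\theta_j ,
$$

which gives the gradient bound. Also $|\{\tilde v\ne\psi\}|\le C_\ell\sum H_j^{3/2}\le C(E_0)\gamma^{1/2}$.

(ii) Fix $b\in(a,d)$, with $b=2a$ if $d=\infty$. Below the level $-a$, $\psi$ is Sobolev. Extend this part to a Sobolev function $v^*$ on $\Omega_0$ by reflecting $(-b,-a)$ affinely onto $(-a,0)$. Cover $\{-b<z<0\}$ by columns $\mathsf Q_j$ of width $2a$ and spacing $a$.

If $H_j\le\delta_aa^2$ with $\delta_a$ small, apply (F3) to $\psi-v^*$. The resulting $v_j$ vanishes on half of $\mathsf Q_j\cap\{z<-a\}$, so

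$$
a^{-1}\|v_j\|_2+\|\nabla v_j\|_2\le C_a\|\nabla(\psi-v^*)\|_{L^2(\mathsf Q_j)} .
$$

Otherwise put $v_j=0$. In both cases $|\{v_j\ne\psi-v^*\}|\le C_aaH_j$. Take $\tilde v=v^*+\zeta(z)\sum\theta_jv_j$, where $\zeta=1$ for $z\ge-a$ and $\zeta=0$ for $z\le-b$. For $d=\infty$ this construction is scale invariant. ∎

**The momentum.** Let $(f,v,\omega)$ be a representation and $v^0=v(\cdot,0)$. The trace theorem and the Cauchy–Schwarz inequality give

$$
\|\nabla v^0\|_{H^{-1/2}}\le C\|\nabla v\|_2,\qquad\|v(\cdot,f)-v^0\|_2\le\|f\|_\infty^{1/2}\|\nabla v\|_2 .\tag{3.5}
$$

Let $w$ be a smooth, compactly supported, horizontal, divergence-free field that is independent of $z$ for $|z|\le1$. Integration by parts gives

$$
\int u\cdot w=\langle\nabla v^0,fw\rangle-\int\big(v(\cdot,f)-v^0\big)\,w\cdot\nabla f+\int_\omega(u-1_{F_f\cap D}\nabla v)\cdot w .\tag{3.6}
$$

Consequently

$$
\Big|\int u\cdot w\Big|\le C\|w\|_{C^1}\big(\|u\|_2+\|\nabla v\|_2\big)\Big(\|f\|_{H^1(\operatorname{supp}w(\cdot,0))}+|\omega\cap\operatorname{supp}w|^{1/2}\Big).\tag{3.7}
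$$

Since $fw_R\to fe_1$ in $H^1$, the limit $P$ exists. For any representation it equals the right side of (3.6) with $w=e_1$.

## 4. The minimal energy

For $f\in H^1(\mathbb R^2)$, let $h$ be harmonic in $\Omega_0$, with $h_z=-f_x$ on $z=0$ and $h_z=0$ on the bed. By the Fourier transform,

$$
\int_{\Omega_0}|\nabla h|^2=\int\frac{k_1^2|\hat f|^2}{|k|\tanh(d|k|)}\,dk\le c_*^{-2}\int\big(gf^2+|\nabla f|^2\big),\tag{4.1}
$$

and $|\widehat{\nabla h}(k,z)|\le C(1+|k|)|\hat f(k)|$. Moreover

$$
\int_{\Omega_0}\nabla v\cdot\nabla h=\langle\partial_xv^0,f\rangle\qquad\text{whenever }\nabla v\in L^2(D_1).\tag{4.2}
$$

For $v$ of bounded support this is Green's formula. In general, approximate $v$ by $\chi_R(v-b)$ using (F5).

**Lemma 3.** *The function $I$ is even, and for $p>0$ the following hold.*

(i) *If $P(S)=p$ and $\lambda>1$, then $I(\lambda p)<\lambda E(S)$.*

(ii) *$I(p)$ is nondecreasing, $I(p)/p$ is nonincreasing, and $I(p)\le c_*p$. Hence $I$ is $c_*$-Lipschitz.*

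(iii) *For large $p$, $I(p)\le Cp^{2/3}$ if $d<\infty$, and $I(p)\le Cp^{4/5}$ if $d=\infty$.*

(iv) *If $d<\infty$, then $I(p)<\sqrt{gd}\,p$.*

*Proof.* Multiplying $\phi$ by a constant shows that $I$ is even and is nondecreasing on $[0,\infty)$.

(i) Let $S_\lambda$ be the image of $S$ under $y\mapsto\lambda y$. By (3.6), $P(S_\lambda)=\lambda p$. The gravitational energy and the measure $\nu_3\,d\mathcal H^2$ are multiplied by $\lambda$. An area element with normal $\nu$ is multiplied by $(\lambda^2-(\lambda^2-1)\nu_2^2)^{1/2}$. Thus

$$
K(S_\lambda)=\lambda K-\tfrac12(\lambda-\lambda^{-1})\int u_2^2\le\lambda K,\qquad U(S_\lambda)\le\lambda U .\tag{4.3}
$$

If both inequalities are equalities, then $u_2=0$ and $J_\phi$ is tangent to $e_2$. Then $\phi$ is independent of $y$, so $u=0$, contrary to $p>0$.

(ii) The monotonicity of $I(p)/p$ follows from (i). Choose a real $f$ with $\hat f\in C_c^\infty(\mathbb R^2\setminus\{0\})$ for which (4.1) is nearly an equality. Then $h$ extends smoothly to $D_1$, and the state $[tf,tc_*h]$ has

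$$
P=t^2c_*\|\nabla h\|_{L^2(\Omega_0)}^2+O(t^3),\qquad E=\frac{t^2}2\Big(c_*^2\|\nabla h\|_{L^2(\Omega_0)}^2+\int gf^2+|\nabla f|^2\Big)+O(t^3).
$$

Hence $\lim_{p\to0}I(p)/p\le c_*$.

(iii) Take $F=F_0$ and $\phi=-t\operatorname{sgn}(x)\chi_R1_{F_0}$ with $R$ large. If $d=2$, then $P$ is a positive constant times $tR$, and $E\le C(t^2+R)$. If $d=\infty$, then $P$ is a positive constant times $tR^2$, and $E\le C(t^2R+R^2)$. Choose $R=p^{2/3}$ or $R=p^{2/5}$ respectively, and choose $t$ so that $P=p$.

(iv) Put $c_0=\sqrt{gd}$. For $\varphi\in C_c^\infty(\mathbb R^2)$ let $\xi=\varepsilon\varphi(\varepsilon x,\varepsilon^2y)$, and consider the state $[c_0\xi_x/g,\ \xi]$. It has $P=\varepsilon(c_0/g)\int\varphi_x^2$ and

$$
E-c_0P\le\frac{\varepsilon^3}2\int\Big(\frac{c_0}g\varphi_x^3+d\varphi_y^2+\frac dg\varphi_{xx}^2\Big)+O(\varepsilon^5).
$$

The integral is negative for a large multiple of any $\varphi$ with $\int\varphi_x^3<0$. Let $\varepsilon\to0$ and use (ii). ∎

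Define $p_*=\inf\{p>0:I(p)<c_*p\}$. By Lemma 3, $p_*$ is finite, it vanishes if $\beta\ge1/3$, and $I(p)<c_*p$ for all $p>p_*$. On $(0,p_*)$ we have $I(p)=c_*p$, so (i) excludes ground states there.

## 5. Existence and stability

**Lemma 4 (local compactness).** *Let $S_n$ be configurations with $\mathcal X_0(S_n;\cdot)$ locally bounded. Along a subsequence, there is a configuration $S$ such that $1_{F_n}\to1_F$ a.e., $u_n\rightharpoonup u$ in $L^2_{\rm loc}$, and $\mu_n\overset*\rightharpoonup\mu_\infty\ge\mu$.*

*Proof.* The limits $F,u,\mu_\infty$ exist by standard compactness. We must construct the potential.

Enumerate the dyadic cubes $\mathsf Q_j\subset D$. Let $t_n^j$ be the mean of the replacement (F3) of $\phi_n$ on $\mathsf Q_j$. By (F1) we may assume that $\arctan(\phi_n-t_n^j)\to\psi^j$ a.e. in $D$. We may also assume that each $t_n^i-t_n^j$ converges in $[-\infty,\infty]$. Put $G_j=\{|\psi^j|<\pi/2\}$.

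By (F3) and Poincaré's inequality, $|\mathsf Q_j\setminus G_j|\le C\mu_\infty(\overline{\mathsf Q}_j)^{3/2}$. At a.e. point, $\mu_\infty(\overline{\mathsf Q})=O(|\mathsf Q|)$ for small cubes containing that point. Hence the $G_j$ cover almost all of $D$. Keep one index from each class of indices with $t_n^i-t_n^j$ bounded. The remaining $G_j$ partition $D$.

If $s_n\to\infty$ slowly enough, then for every $j$

$$
\min\{1,(s_n-|\phi_n-t_n^j|)_+\}\to1_{G_j}\quad\text{a.e.}\tag{5.1}
$$

By (F1), $\mathcal H^2\llcorner\partial^*G_j\le\mu_\infty$ in $D$. A point lies in at most two of these reduced boundaries, so the total perimeter of the partition is locally finite. Apply (F1) to $\phi_n-\sum_jt_n^j1_{G_j}$. Its limit is finite a.e., belongs to $\mathcal G(D)$, and has gradient $u$. Multiply this limit by $1_F$ to define $\phi$.

By the structure theorem for such partitions [1, §4.4], $\Gamma\subset\bigcup_j(J_{\psi^j}\cup\partial^*G_j)$. Apply (F2) to $1_{F_n}\arctan(\phi_n-t_n^j)$ and to $1_{F_n}$ times the functions in (5.1). This gives $\mu_\infty\ge2\mathcal H^2\llcorner\Gamma$. Also $\mu_\infty\ge\mathcal H^2\llcorner\partial^*F$, and these two measures are mutually singular. ∎

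**Lemma 5 (vanishing).** *If $E(S_n)$ is bounded and $\gamma_n=\sup_XU(S_n;B_1(X))\to0$, then*

$$
\limsup\big(c_*|P(S_n)|-E(S_n)\big)\le0 .
$$

*Proof.* Take the representations of Proposition 2(i). Then $|\omega_n|\to0$. By (3.4) and the Lipschitz bound, $\|f_n\|_\infty\to0$. Let $f_n^\delta=f_n*\varrho_\delta$ be a mollification, so that $\|f_n-f_n^\delta\|_{H^{1/2}}\le C\delta^{1/2}$. Let $h_n$ correspond to $f_n^\delta$ as in Section 4. By (3.5), (3.6) and (4.2),

$$
P(S_n)=\int_{\Omega_0}\nabla v_n\cdot\nabla h_n+O(\delta^{1/2})+o(1).
$$

For fixed $\delta$, $\nabla h_n(\cdot,z)$ is bounded in $L^2\cap L^\infty$, uniformly in $n$ and $z$. In $\Omega_0$ we have $\nabla v_n=u_n$ outside $\omega_n\cup\{|z|\le\|f_n\|_\infty\}$. We may therefore replace $\nabla v_n$ by $u_n$ in the last formula.

Let $Z_n'=Z_n\cup\{|\nabla f_n|>\delta\}$. By (3.4), its measure is bounded, and its measure in unit discs tends to zero uniformly. Hence $\|1_{Z_n'}*\varrho_\delta\|_2\to0$. Since $f_n$ and $\nabla f_n$ are uniformly bounded,

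$$
\int g|f_n^\delta|^2+|\nabla f_n^\delta|^2\le\int_{\mathbb R^2\setminus Z_n'}\big(gf_n^2+|\nabla f_n|^2\big)+o(1)\le2(1+\delta^2)U(S_n)+o(1).
$$

By (4.1), $c_*|P(S_n)|\le2\big((1+\delta^2)K(S_n)U(S_n)\big)^{1/2}+O(\delta^{1/2})+o(1)$. Let $n\to\infty$ and then $\delta\to0$. ∎

Now fix $p>p_*$ and a sequence with $P(S_n)\to p$ and $E(S_n)\to I(p)<c_*p$. By Lemma 5, along a subsequence some unit balls carry energy bounded away from zero. After horizontal translations, these balls stay at bounded distance from points $X_n=(0,0,z_n)$, where either $z_n\equiv0$ or $z_n\to\pm\infty$.

Passing to a further subsequence, the measures $E(S_n;X_n+\cdot)$ converge weakly\* to a measure of total mass $M>0$, and $u_n(X_n+\cdot)\rightharpoonup u$. The limit $q=\lim_R\int u\cdot w_R$ exists in each of the three cases.

* If $z_n\equiv0$, Lemma 4 gives a state $S$ with $E(S)\le M$ and $P(S)=q$. Here we use that the excess area measure is $\mu+\partial_z1_F$.
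* If $z_n\to+\infty$, the gravitational bound forces the limit to be all air. Thus $u=0$ and $q=0$.
* If $z_n\to-\infty$, then $d=\infty$. Lemma 4 gives a limit $(\mathbb R^3,\phi)$ with $\frac12\|u\|_2^2+2\mathcal H^2(J_\phi)\le M$. Shift $z_n$ by a constant so that $u$, if nonzero, is nonzero on both sides of $z=0$. The lower half and the reflected upper half of $\phi$ define states $S^\pm$ with $F=F_0$. They satisfy $E(S^+)+E(S^-)\le M$. Since $w_R$ is horizontal and even in $z$, also $P(S^+)+P(S^-)=q$.

**Lemma 6 (splitting).** $I(p-q)\le I(p)-M$.

*Proof.* Centre $Q_R$, $\chi_R$ and $w_R$ at $X_n$. Take the representations of Proposition 2(i), and fix $\delta\in(0,1)$. The shells $\mathcal N_R=Q_{8R}\setminus Q_R$ with $R=8^k$ are disjoint. So there are arbitrarily large $R$ for which, along a subsequence,

$$
|\omega_n\cap\mathcal N_R|+\|\nabla v_n\|_{L^2(\mathcal N_R\cap D_1)}^2+\|f_n\|_{H^1(\mathcal N_R\cap\{z=0\})}^2\le\delta^2 .
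$$

Put $\tilde f_n=(1-\chi_R(\cdot,0))f_n$ and $\tilde v_n=v_n-\chi_R(v_n-b_n)$, with $b_n$ the mean in (F5). (If $z_n\to+\infty$, simply $\tilde v_n=v_n$.) Let $T_n$ equal $[\tilde f_n,\tilde v_n]$ in $Q_{\rho_n}$ and $S_n$ outside, where $\rho_n\in(2R,3R)$ is given by (F4). Then

$$
E(T_n)\le E(S_n)-E(S_n;Q_R)+C\delta^2 .
$$

Let $\tilde u_n$ be the velocity of $T_n$. Since $T_n=S_n$ outside $Q_{3R}$,

$$
P(S_n)-P(T_n)=\int u_n\cdot w_R+\int u_n\cdot(w_{3R}-w_R)-\int\tilde u_n\cdot w_{3R}.
$$

The last two terms are $O(\delta)$ by (3.7), where for $T_n$ we use the representation $(\tilde f_n,\tilde v_n,\omega_n\setminus Q_{\rho_n})$. If $R$ and then $n$ are large, we obtain $|P(T_n)-(p-q)|\le C\delta$ and $E(T_n)\le I(p)-M+C\delta$. The lemma follows because $I$ is continuous. ∎

**Proof of existence and of (f).** Put $\bar c=I(p)/p$. By Lemma 3(i), any state $T$ satisfies

$$
E(T)>\bar c\,|P(T)|\qquad\text{if }|P(T)|<p\text{ and }K(T)>0 .\tag{5.2}
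$$

Since $M>0$, Lemma 6 gives $|p-q|<p$. So $q>0$ and $u\ne0$, which excludes $z_n\to+\infty$. Also $I(p-q)\ge\bar c\,|p-q|$, and therefore

$$
M\le\bar c\min(p,q).\tag{5.3}
$$

If $z_n\to-\infty$, then $0<E(S^\pm)<I(p)$, so $|P(S^\pm)|<p$. Then (5.2) gives $M>\bar cq$, contrary to (5.3).

Thus $z_n\equiv0$. By (5.2) and (5.3), $q\ge p$ and $E(S)\le I(p)$. If $q>p$, multiplying $\phi$ by $p/q$ would give a state of momentum $p$ and energy below $I(p)$. So $q=p$ and $S$ is a ground state.

The kinetic, gravitational and surface energies are each lower semicontinuous, and their sum converges. Hence each converges. Together with $u_n\rightharpoonup u$ and $1_{F_n}\to1_F$ a.e., this proves (f). ∎

## 6. The equations and the amplitude

From now on $S$ is a ground state with $p>p_*$.

**Proof of (a).** For any state $S'$ with $P(S')\ne0$, rescaling its potential gives

$$
K(S')\,p^2/P(S')^2+U(S')\ge K+U .\tag{6.1}
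$$

With $S'=S_\lambda$, (4.3) yields $K/\lambda+\lambda U\ge K+U$ for $\lambda>1$. So $K\le U$, and

$$
0<c=2K/p\le I(p)/p<c_* .\tag{6.2}
$$

If $S'=S$ outside a bounded set, then

$$
P(S')-p=\int(u_1'-u_1).\tag{6.3}
$$

Replacing $\phi$ by $\phi+t\zeta1_F$ does not increase $U$. Differentiating the first term of (6.1) at $t=0$ gives (1.2).

Next transport $F$ and $\phi$ by the flow of $\Psi$. By (6.1), the derivative of $E-cP$ vanishes, that is,

$$
\int_{F\cap D}\big[-\Pi\operatorname{div}\Psi-V_i\,u_j\,\partial_i\Psi_j+g\Psi_3\big]+\int\operatorname{div}_\Sigma\Psi\,d\mu=0 .
$$

By (1.2) with $\zeta=\Psi_1$, we may replace $u_j$ by $V_j$. This is (1.3). ∎

**Proof of (d).** The speed bounds follow from (6.2) and Lemma 3(iii). Suppose $\Sigma\subset\{z\ge-a\}$ with $1\le a<d$. Proposition 2(ii) and (3.7) give

$$
p\le CC_a^{3/2}a^{1/2}(KU)^{1/2}\le CC_a^{3/2}a^{1/2}I(p),
$$

where we take $C_a\ge1$. If $d=2$, this fails for each fixed $a<2$ once $p$ is large. If $d=\infty$, it gives $a\ge p^{2/5}/C$. ∎

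## 7. Regularity

### 7.1 Almost minimality

By (6.3) and the Lipschitz bound on $I$,

$$
E(S)\le E(S')+c_*\int|u-u'|\qquad\text{if }S'=S\text{ outside a bounded set}.\tag{7.1}
$$

Take $S'=(F_0,0)$ inside a ball of radius $r\le1$. This does not increase the gravitational energy, so $\mathcal X_0(S;B_r)\le Cr^2+c_*\int_{B_r}|u|$. Hence $\mathcal X_0(S;B_r)\le Cr^2$.

Call a configuration $T$ a *$\Lambda$-minimizer* in an open set $O$ if

$$
\mathcal X_0(T;B_r)\le\mathcal X_0(T';B_r)+\Lambda r^{5/2}\tag{7.2}
$$

for all balls $B_r\subset O$ with $r\le1$ and all configurations $T'$ equal to $T$ outside a compact subset of $B_r$.

To check (7.2) for $S$, we may assume $\mathcal X_0(S';B_r)\le Cr^2$, and then $\int|u-u'|\le Cr^{5/2}$. Thus, in balls centred at height $z_0$, $S$ satisfies (7.2) with $\Lambda=C(1+|z_0|)$. For competitors with $F'\triangle F_0\subset F\triangle F_0$, it does so with $\Lambda=C$. These constants are independent of $p$ and locally uniform in $g$.

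### 7.2 Regularity at points of small excess

Define

$$
Y_0(X,r)=r^{-2}\mathcal X_0(B_r(X)),\qquad Y_1(X,r)=r^{-2}\min_{|e|=1}\mathcal X_e(B_r(X)).
$$

**Proposition 7.** *There are absolute constants $\varepsilon_0>\varepsilon_1>0$ such that the following hold for every $\Lambda$-minimizer in $B_r(X_0)$, $r\le1$.*

(i) *If $X_0\in\overline D$ and $Y_0(X_0,r)+\Lambda r^{1/2}\le\varepsilon_0$, then $X_0\notin\Sigma$.*

(ii) *Suppose $X_0\in\Sigma$, $B_r(X_0)\subset D$, $|e|=1$ and $r^{-2}\mathcal X_e(B_r(X_0))+\Lambda r^{1/2}\le\varepsilon_1$. Then in $B_{r/4}(X_0)$ the set $\Gamma$ is null and $\Sigma=\partial F$ is a $C^{1,1/4}$ surface, with $|\nu-e|\le\frac12$ and $[\nu]_{C^{0,1/4}}\le Cr^{-1/4}$.*

*Proof.* For $i=0,1$ we prove that there are $\tau\in(0,\frac18)$ and $\varepsilon,\theta>0$ such that

$$
Y_i(X,s)\le\varepsilon,\quad\Lambda s^{1/2}\le\theta\,Y_i(X,s)\quad\Longrightarrow\quad Y_i(X,\tau s)\le\tau^{1/2}Y_i(X,s).\tag{7.3}
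$$

For $i=0$ we assume $X\in\overline D$. For $i=1$ we assume $X\in\Sigma$ and $B_s(X)\subset D$. The argument is run first for $i=0$, which proves (i), and then for $i=1$, where (i) is used.

Fix a small $\tau$ and suppose that (7.3) fails along a sequence with $\varepsilon,\theta\to0$. Rescale $B_s(X)$ to $B_2$ and multiply the potentials by $(s/2)^{-1/2}$. If $i=0$, put $e=0$. If $i=1$, rotate so that the optimal vector is $e=e_3$. We obtain configurations $S_n$ with $0<\epsilon_n=\mathcal X_e(S_n;B_2)\to0$, which minimize $\mathcal X_e$ up to an error $o(\epsilon_n)$.

*Step 1: approximation.* Let $i=0$. By the isoperimetric inequality, $F_n$ or its complement has volume $O(\epsilon_n^{3/2})$ in $B_2$.

If $F_n$ is the small set, the bed eventually misses $Q_{3/4}$. Fill a cube $Q_{\rho_n}$, $\frac12<\rho_n<\frac34$, with air using (F4). This gives $\mathcal X_0(S_n;Q_{1/2})=o(\epsilon_n)$, contrary to the failure of (7.3).

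So the complement is small. Apply (F3) to the part of $Q_1$ above the bed, and extend by reflection. We obtain $v_n\in H^1(Q_1)$ such that $S_n=(\mathbb R^3,v_n)$ in $Q_1$ outside a set $\omega_n$. The part of $Q_1$ above the bed converges to $G=Q_1\cap\{z>-t\}$ for some $t\in[0,1]$. In this case all terms below involving $f_n$ or $f$ are omitted, and $F_{f_n}$ means $\mathbb R^3$.

Let $i=1$. The perimeters are locally bounded and $\int|\nu-e_3|^2\to0$. Hence $F_n$ converges in $B_2$ to a set $\{z<t\}$, and $\mathcal X_0(S_n;\cdot)\overset*\rightharpoonup\mathcal H^2\llcorner\{z=t\}$. Since $0\in\Sigma_n$, part (i) forces $t=0$.

Apply Lemma 1 on $Q_1'$. The mean $\bar m_n$ of $m_n$ tends to zero. By (3.1) and the planar Sobolev inequality, $\|m_n-\bar m_n\|_2^2\le C\epsilon_n$. So the right side of (3.2) is $O(\epsilon_n)$, and $f_n\to0$ uniformly. By isoperimetry, $|(F_n\triangle F_{f_n})\cap Q_1|\le C\epsilon_n^{3/2}$. Flatten by $\Theta$, apply (F3) and reflect, as in Proposition 2. We obtain $v_n\in H^1(Q_1)$ with $S_n=[f_n,v_n]$ in $Q_1$ outside a set $\omega_n$. Put $G=Q_1\cap\{z<0\}$.

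In both cases

$$
\|\nabla f_n\|_2^2+\|\nabla v_n\|_2^2\le C\epsilon_n,\qquad|\omega_n|\le C\epsilon_n^{3/2}.
$$

*Step 2: the limit problem.* Let $\alpha_n,b_n$ be the means of $f_n,v_n$. Along a subsequence,

$$
\epsilon_n^{-1/2}(f_n-\alpha_n)\to f,\qquad\epsilon_n^{-1/2}(v_n-b_n)\to v,
$$

weakly in $H^1$ and strongly in $L^2$. Let $\lambda$ be the weak\* limit in $Q_1$ of $\epsilon_n^{-1}\mathcal X_e(S_n;\cdot)$. Let $\lambda'$ be that of $\epsilon_n^{-1}(|\nabla v_n|^2dX+|\nabla f_n|^2\mathcal H^2\llcorner\{z=0\})$. Consider only radii $\rho<1$ with $(\lambda+\lambda')(\partial Q_\rho)=0$, and put

$$
\mathcal D(f,v;\rho)=\frac12\int_{Q_\rho'}|\nabla f|^2+\frac12\int_{G\cap Q_\rho}|\nabla v|^2 .
$$

Off $Z_n$, the excess area density is $|\nabla f_n|^2/(1+\sqrt{1+|\nabla f_n|^2})$, and its denominator tends to 2 in measure. Since $|Z_n|,|\omega_n|\to0$, weak lower semicontinuity gives $\mathcal D(f,v;\rho)\le\lambda(Q_\rho)\le1$.

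Let $\bar f,\bar v$ be smooth. Let $\zeta$ be a cutoff equal to 1 on $Q_\rho$ and supported in $Q_{\rho+\delta}$, with $|\nabla\zeta|\le C/\delta$. Replace $f_n$ and $v_n$ by

$$
f_n+\zeta(\cdot,0)\big(\alpha_n+\epsilon_n^{1/2}\bar f-f_n\big),\qquad v_n+\zeta\big(b_n+\epsilon_n^{1/2}\bar v-v_n\big).
$$

Glue the resulting configuration to $S_n$ at a radius in $(\rho+\delta,\rho+2\delta)$. By (F4) the gluing costs $o(\epsilon_n)$. With $\mathcal N=\overline Q_{\rho+2\delta}\setminus Q_\rho$, almost minimality gives

$$
\begin{aligned}
\lambda(Q_\rho)\le{}&\mathcal D(\bar f,\bar v;\rho)+C\lambda'(\mathcal N)+C\int_{\mathcal N}\big(|\nabla\bar v|^2+\delta^{-2}|\bar v-v|^2\big)\\
&+C\int_{\mathcal N\cap\{z=0\}}\big(|\nabla\bar f|^2+\delta^{-2}|\bar f-f|^2\big).
\end{aligned}
$$

By density this holds for all $H^1$ pairs $(\bar f,\bar v)$. For pairs equal to $(f,v)$ outside $Q_\rho$, letting $\delta\to0$ gives $\lambda(Q_\rho)\le\mathcal D(\bar f,\bar v;\rho)$.

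Hence $\lambda(Q_\rho)=\mathcal D(f,v;\rho)$, and $(f,v)$ minimizes $\mathcal D$. So $f$ is harmonic, and $v$ is harmonic in $G$ with zero Neumann data on $\partial G\cap Q_1$. By reflection, $|\nabla v|\le C$ on $G\cap Q_{1/2}$. Also $|\nabla^2f|\le C$ on $Q_{1/2}'$.

*Step 3: decay.* Choose $\rho\in(2\tau,4\tau)$. For $i=0$ we have $\lambda(Q_\rho)\le C\tau^3$.

For $i=1$, put $L=\nabla f(0)$ and let $e_n$ be the unit vector in the direction $(-\epsilon_n^{1/2}L,1)$. By (3.2),

$$
\int_{\partial^*F_n\cap Q_\rho}\nu\,d\mathcal H^2=\int_{Q_\rho'}(-\nabla f_n,1)+O(\epsilon_n).
$$

Therefore

$$
\epsilon_n^{-1}\mathcal X_{e_n}(S_n;Q_\rho)\to\lambda(Q_\rho)+\int_{Q_\rho'}\big(\tfrac12|L|^2-L\cdot\nabla f\big)=\mathcal D(f-L\cdot x',v;\rho)\le C\tau^3 .
$$

In both cases $\limsup Y_i(X,\tau s)/Y_i(X,s)\le C\tau$, with $C$ absolute. If $C\tau<\tau^{1/2}$, this is a contradiction. Thus (7.3) holds.

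*Step 4: iteration.* Put $\widetilde Y(s)=\max\{Y_i(X,s),\ \tau^{-5/2}\theta^{-1}\Lambda s^{1/2}\}$. By (7.3) and the trivial bound $Y_i(X,\tau s)\le\tau^{-2}Y_i(X,s)$, we have $\widetilde Y(\tau s)\le\tau^{1/2}\widetilde Y(s)$ whenever $\widetilde Y(s)\le\varepsilon$. For small $\varepsilon_i$ it follows that

$$
Y_i(X,s)\le C\varepsilon_i(s/r)^{1/2}
$$

for all admissible $X\in B_{r/2}(X_0)$ and $s\le r/2$.

For $i=0$, the measure $\mu$ has zero two-dimensional density throughout $B_{r/2}(X_0)$. Being rectifiable, it vanishes there. This proves (i).

For $i=1$, the same reasoning shows that $\Gamma$ is null. By (i), $\mathcal H^2(\partial^*F\cap B_s(X))\ge(Y_0-Y_1)s^2\ge\varepsilon_0s^2/4$ for $X\in\Sigma$. Since $1-\nu\cdot e=\frac12|\nu-e|^2$, the optimal vectors satisfy

$$
|e(X,s)-e(X',s/2)|^2\le C\varepsilon_1(s/r)^{1/2}\qquad(X,X'\in\Sigma,\ |X-X'|\le s/2).
$$

Summing over dyadic scales shows that every point of $\Sigma\cap B_{r/4}(X_0)$ lies in $\partial^*F$, and that $\nu$ obeys the stated bounds. By De Giorgi's theorem [11, Thm. 4.11], a boundary on which the reduced normal exists everywhere and is continuous is a $C^1$ surface. This proves (ii). ∎

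**Remark.** For $i=0$ we used only competitors that enlarge whichever of $F$ and its complement fills most of the ball. By the isoperimetric inequality, this majority phase stays the same throughout the iteration if $\varepsilon_0$ is small. Suppose that $B_r(X_0)$ misses $\{z=0\}$ and $|(F\triangle F_0)\cap B_r(X_0)|\le\varepsilon_0r^3$. Then all these competitors satisfy $F'\triangle F_0\subset F\triangle F_0$. So (i) applies to the ground state with $\Lambda=C$, whatever the height of $X_0$.

### 7.3 Contact points

**Lemma 8.** *Near $\mathcal H^2$-a.e. $X_0\in\Gamma$, the water is the union of two disjoint $C^{1,1/4}$ domains that are tangent at $X_0$. In each of them $\phi$ has no jumps, and $\Sigma$ is the union of their boundaries.*

*Proof.* At $\mathcal H^2$-a.e. $X_0\in\Gamma$, as $r\to0$,

$$
r^{-2}\int_{B_r(X_0)}|u|^2\to0,\qquad r^{-2}\mu(B_r(X_0))\to2\pi,\tag{7.4}
$$

and $\phi$ has one-sided approximate limits $\phi^-<\phi^+$. Fix $t$ and $s>0$ with $\phi^-<t-s<t+s<\phi^+$. Constants below may depend on $X_0$ and $s$.

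*Step 1: a gap in the values of $\phi$.* Put $h=\max\{|X-X_0|/r,\ |\phi-t|/s\}$. For $\frac12\le\theta\le1$ let

$$
W_\theta=F\cap\{h<\theta\},\qquad N(\theta)=\mathcal H^2\big((\partial^*W_\theta\cap F^{(1)})\setminus\Gamma\big).
$$

The coarea formula gives

$$
\int_{\theta_1}^{\theta_2}N\le\frac{|W_{\theta_2}|}r+\frac1s\int_{W_{\theta_2}}|u| .\tag{7.5}
$$

For a.e. $\theta$, replace the water in $W_\theta$ by air. The multiplicity of $\mu$ falls by one on $\partial^*W_\theta\cap(\partial^*F\cup\Gamma)$. It rises by one on the rest of $\partial^*W_\theta$, which has area $N(\theta)$, and it rises nowhere else. So (7.1) gives

$$
\frac12\int_{W_\theta}|u|^2+\mathcal H^2(\partial^*W_\theta)\le2N(\theta)+c_*\int_{W_\theta}|u|+C|W_\theta| .
$$

Put $b(\theta)=r^{-2}\big(\int_{W_\theta}|u|^2+|W_\theta|^{2/3}\big)$. Then $b(1)\to0$ as $r\to0$. For small $r$, the isoperimetric inequality gives $r^2b(\theta)\le CN(\theta)$. By (7.5),

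$$
b(\theta_1)\le\frac C{\theta_2-\theta_1}\Big(b(\theta_2)^{3/2}+r^{1/2}b(\theta_2)^{5/4}\Big).
$$

The numbers $b_j=b(\frac12+2^{-j-1})$ therefore satisfy $b_{j+1}\le C2^jb_j^{5/4}$. They tend to zero if $r$ is small. So $|W_{1/2}|=0$.

In $B=B_{r/2}(X_0)$, the set $F$ thus splits into the sets $F^\pm=F\cap\{\pm(\phi-t)\ge s/2\}$, which have finite perimeter by the coarea formula. Put $S^\pm=(F^\pm,\phi1_{F^\pm})$. Since $\phi$ jumps across $\partial^*F^+\cap\partial^*F^-$,

$$
\mathcal X_0(S;\cdot)=\mathcal X_0(S^+;\cdot)+\mathcal X_0(S^-;\cdot)\quad\text{in }B.\tag{7.6}
$$

*Step 2: each side is a $\Lambda$-minimizer by itself.* Let $T=(G,\psi)$ be a competitor for $S^-$ in a ball contained in $B$. The set $G$ may overlap $F^+$. Define $\widetilde S$ by $\widetilde F=G\triangle F^+$, with potential $\psi$ on $G\setminus F^+$ and $\phi$ on $F^+\setminus G$. This is a competitor for $S$, and we claim that

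$$
\mathcal X_0(\widetilde S;\cdot)\le\mathcal X_0(T;\cdot)+\mathcal X_0(S^+;\cdot).\tag{7.7}
$$

This is clear for the kinetic part. For the surface part, $G$ and $F^+$ have densities in $\{0,\frac12,1\}$ at $\mathcal H^2$-a.e. point. There are three cases.

* If one density is 0, then $\widetilde S$ has the multiplicity of the other configuration.
* If both are $\frac12$, the multiplicity on the right is 2, which is the largest possible on the left.
* If one is 1 and the other is $\frac12$ or 1, the multiplicity on the left is 1 or 0 respectively.

This proves (7.7). By (7.2), (7.6) and (7.7), $S^-$ is a $\Lambda$-minimizer in $B$. The same holds for $S^+$.

*Step 3: both sides are flat.* The blow-ups of $F^\pm$ at $X_0$ are complementary half-spaces. By lower semicontinuity, each perimeter has lower density at least 1 at $X_0$. By (7.4) and (7.6), $\rho^{-2}\mathcal X_0(S^\pm;B_\rho(X_0))\to\pi$.

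The rescaled perimeters therefore converge strictly, so $\rho^{-2}\int_{\partial^*F^\pm\cap B_\rho(X_0)}\nu$ tends to $\pi$ times a unit vector. Thus $Y_1(X_0,\rho)\to0$ for both $S^\pm$. Apply Proposition 7(ii) to each. ∎

## 8. Completion of the proof

**Proof of (b).** By the standard density theorems, $Y_0(X,r)\to0$ at $\mathcal H^2$-a.e. point outside $\partial^*F\cup\Gamma$, and $Y_1(X,r)\to0$ at $\mathcal H^2$-a.e. point of $\partial^*F$. Proposition 7 and Lemma 8 then show that $\Sigma=\partial^*F\cup\Gamma$ up to a null set. They also show that a.e. point of $\Sigma\cap D$ has a neighbourhood containing one or two $C^{1,1/4}$ sheets. Such points form a relatively open set.

By (1.2), on the water side of each sheet $\phi-cx$ is a weak solution of the homogeneous Neumann problem. By Schauder theory it is $C^{1,1/4}$ up to the sheet.

At a single sheet, integration by parts turns (1.3) into $\int_\Sigma\Pi\,\nu\cdot\Psi=\int_\Sigma\operatorname{div}_\Sigma\Psi$. This is the prescribed mean curvature equation with right side in $C^{0,1/4}$, so the sheet is $C^{2,1/4}$. Alternating the Schauder estimates for the two equations gives $C^\infty$ regularity. The exceptional set is bounded by (c). ∎

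**Proof of (c) and (e).** Fix $r_1\le\frac18$ so that $\Lambda r_1^{1/2}\le\varepsilon_1/2$ for the height-independent constants $\Lambda$ of Section 7.1, including that for $|z_0|\le1$. Let $X_0\in\Sigma$ satisfy $E(S;B_1(X_0))\le\delta$, with $\delta$ small.

If $|z_0|\ge\frac12$, then $|(F\triangle F_0)\cap B_{1/4}(X_0)|\le C\delta$, and (2.1) gives $\mathcal X_0(S;B_{1/8}(X_0))\le C\delta$. The Remark after Proposition 7 then gives $X_0\notin\Sigma$, a contradiction. So $|z_0|<\frac12$, and Proposition 7(ii) applies at radius $r_1$ with $e=e_3$. Near $X_0$, the surface is one sheet with $\nu_3\ge\frac12$ and uniform $C^{1,1/4}$ bounds.

Since $E(S)<\infty$, this applies to all $X_0\in\Sigma$ with $|X_0|$ large. A distant vertical line lies in $F$ below $z=-\frac12$ and in air above $z=\frac12$. It crosses $\Sigma$ only transversally and from water to air, hence exactly once. So $\Sigma$ is a graph outside a bounded set. The uniform estimates and the finiteness of the energy give $\eta,\nabla\eta,u\to0$.

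If $p<p_1:=\delta/c_*$, then $E(S)<\delta$ and the same argument applies everywhere. The number $\delta$ can be chosen locally uniformly in $g$. For $\beta\ge1/3$ we have $p_*=0<p_1$. At $\beta=1/3$, choose a state with $0<P<p_1/2$ and $E<c_*P$. Both $E$ and $c_*$ are continuous in $g$, so $p_*<p_1$ also for nearby $\beta$. This proves (e).

Finally, suppose that $\eta=0$ outside a disc. On that part of the surface, $V$ is a horizontal gradient field with $|V|=c$, so it is constant along straight lines in its own direction. From any point, one of the two half-lines avoids the disc. Since $u\to0$ at infinity, $u=0$ on that part of the surface.

By unique continuation, $u=0$ in the unbounded component $\Omega_\infty$ of the water minus $\Sigma$. Testing (1.2) with $\zeta1_{\Omega_\infty}$ shows that $\Omega_\infty$ is invariant under translations in $x$. Hence $\Omega_\infty=\Omega_0$ up to a null set. The remaining water $W$ is bounded and lies above $z=0$.

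Test (1.3) with $\Psi=\zeta e_3$, where $\zeta$ vanishes near the bed and equals 1 near $\overline W$ and near the non-flat part of $\Sigma$. The contributions of $\Omega_0$ and of $\Sigma$ vanish, leaving $g|W|=0$. Thus $u\equiv0$, contrary to $p>0$. This proves (c) and completes the proof of the theorem. ∎
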